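\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\e}{\mathrm{e}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\diam}{\operatorname{diam}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainA}{Theorem A}
\newtheorem*{mainB}{Theorem B}
\newtheorem*{mainC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[The strict growth--cogrowth inequality]
{The strict growth--cogrowth inequality\\ for acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 20F65, 20F69; Secondary: 20F67.}
\keywords{growth, cogrowth, critical exponent, divergent group, acylindrically hyperbolic group, contracting element.}

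\begin{document}

\begin{abstract}
Let $G$ be an acylindrically hyperbolic group with an arbitrary finite generating set and $N$ an infinite normal subgroup. We prove that the exponential growth rates satisfy $\omega_N+\frac12\omega_{G/N}\ge\omega_G$, with equality if and only if $G/N$ grows subexponentially. We obtain the same statement for divergent actions with a contracting element, and a version of the inequality for subgroups which are not normal. This extends and sharpens results of Jaerisch--Matsuzaki and of Coulon. Examples show that divergence cannot be dropped and that the factor $\frac12$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with a length function $|\cdot|$ of one of the following two kinds.
\begin{enumerate}
\item[(I)] $G$ is finitely generated and acylindrically hyperbolic, and $|\cdot|$ is the word length for any finite generating set.
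\item[(II)] $G$ is not virtually cyclic, it acts properly by isometries on a proper geodesic space $X$ with a (strongly) contracting element, and $|g|=d(o,go)$ for a point $o\in X$.
\end{enumerate}
A subgroup $H<G$ has two exponential growth rates attached to it, its own and that of its coset space:
\begin{align*}
\omega_H&:=\limsup_{R\to\infty}\frac1R\log\#\{g\in H\colon |g|\le R\},\\
\omega_{G/H}&:=\limsup_{R\to\infty}\frac1R\log\#\{Hg\colon g\in G,\ |g|\le R\}.
\end{align*}
We always assume $\omega_G<\infty$. Since $G$ contains a non-abelian free group, $\omega_G>0$. We call $G$ \emph{divergent} if $\sum_{g\in G}\e^{-\omega_G|g|}=\infty$, and \emph{convergent} otherwise. In case~(I) the cardinalities of balls are submultiplicative, so $G$ is always divergent. If $N$ is an infinite normal subgroup, one expects that $N$ and $G/N$ cannot both grow slowly. The precise form of this expectation is the \emph{growth--cogrowth inequality}
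\begin{equation}\label{GC}
\omega_N+\tfrac12\,\omega_{G/N}\ \ge\ \omega_G .
\end{equation}

The subject goes back to R.~Grigorchuk \cite{Gri}, who showed that $\omega_N>\frac12\omega_G$ for a free group with a free basis. Grigorchuk and P.~de la Harpe \cite{GH} asked whether the same holds for hyperbolic groups. The bound was proved by T.~Roblin \cite{Rob} for divergent groups acting on CAT$(-1)$-spaces, and by K.~Matsuzaki, Y.~Yabuki and J.~Jaerisch \cite{MYJ} for divergent groups acting on Gromov hyperbolic spaces. In case~(II) it is due to G.~Arzhantseva and C.~Cashen \cite{AC} for purely exponential growth, and to R.~Coulon \cite{Cou} and W.~Yang \cite{Yang22} for all divergent groups. The inequality~\eqref{GC} was introduced by Jaerisch and Matsuzaki \cite{JM} for free groups. Coulon \cite{Cou} established it throughout case~(II) by means of Patterson--Sullivan measures. For results in this direction on confined subgroups see \cite{CGYZ}.

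As far as we know, three questions remained open. First, all these results need a contracting element for the metric in which one counts. They say nothing about a general word metric on a mapping class group, where pseudo-Anosov elements can fail to be contracting \cite{RV}. Does~\eqref{GC} hold in case~(I)? Second, what is left of it for a general subgroup? Third, when does equality occur? Our first result answers the first two questions.

\begin{mainA}
Let $G$ be as in {\rm (I)} or {\rm (II)}. Every subgroup $H<G$ with $\omega_{G/H}<\omega_G$ satisfies
\[ \omega_H+\tfrac12\,\omega_{G/H}\ \ge\ \omega_G .\]
For an infinite normal subgroup the inequality holds without any condition on the quotient.
\end{mainA}

The trivial subgroup shows that the condition $\omega_{G/H}<\omega_G$ is needed in general. Some negative curvature is needed as well. Indeed, give $F_2\times F_2$ the word metric whose balls are products of standard balls. Then $N=F_2\times\{1\}$ has $\omega_N=\omega_{G/N}=\frac12\omega_G$.

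Our main result answers the third question for all divergent groups.

\begin{mainB}
Let $G$ be as in {\rm (I)}, or as in {\rm (II)} and divergent. Let $N$ be an infinite normal subgroup. Then equality holds in~\eqref{GC} if $\omega_{G/N}=0$, and otherwise
\[ \omega_N+\tfrac12\,\omega_{G/N}\ >\ \omega_G .\]
In particular $\omega_N>\frac12\omega_G$.
\end{mainB}

In case~(II) this single statement contains, for divergent groups, both~\eqref{GC} and the bound $\omega_N>\frac12\omega_G$, which are separate results in \cite{Cou}. In case~(I) it answers the question of Grigorchuk and de la Harpe for every word metric on every acylindrically hyperbolic group. Neither theorem leaves room for improvement:

\begin{mainC}
{\rm (a)} For every $x\in(0,1]$ there are a convergent group $G$ as in {\rm (II)}, acting on a tree, and an infinite normal subgroup $N$ with $\omega_G=1$, $\omega_{G/N}=x$ and $\omega_N=1-\frac x2$.

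{\rm (b)} Let $G$ range over the non-abelian free groups of finite rank with their free bases, and $N$ over their non-trivial normal subgroups. Then the closure of the set of pairs $(\omega_{G/N}/\omega_G,\ \omega_N/\omega_G)$ is the triangle
\[ \{(x,y)\colon 0\le x\le1,\ \ 1-\tfrac x2\le y\le 1\}.\]
\end{mainC}

The proofs use no boundary measures. If there are few cosets, then many pairs of words $w,w'$ lie in the same coset, and each such pair gives an element $ww'^{-1}$ of $H$. We choose the words so that this element essentially remembers the pair. This is a combinatorial counterpart of R.~Brooks' estimate of the bottom of the spectrum by volume growth \cite{Br}. For Theorem~B we first produce many elements which are much shorter in $G/N$ than in $G$. We do so by inserting a long element of $N$ at many places, in the spirit of the critical gap argument of F.~Dal'bo, J.-P.~Otal and M.~Peign\'e \cite{DOP}.

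Here is a plan of the article. Section~\ref{prelim} puts the two cases into a common framework of axes and projections, and Section~\ref{products} deals with products which can be decoded from their value. Section~\ref{collisions} contains the counting of pairs and the proof of Theorem~A. In Section~\ref{runs} we show that a divergent group has many elements without long projections to axes. This is the only step at which the lack of contraction in case~(I) requires an extra argument. Theorem~B is proved in Section~\ref{strict} and Theorem~C in Section~\ref{conclusion}.

\section{Preliminaries on axes and projections}\label{prelim}

We begin by fixing an auxiliary action and recalling its properties. The material is standard; see \cite{BBF,DGO,Sis18} for case~(I), and \cite[Section~2]{Cou} and \cite[Section~2]{Yang19} for case~(II).

In case~(I) we fix a non-elementary acylindrical action of $G$ on a graph $Y$ quasi-isometric to a tree. Such an action exists by a theorem of S.~Balasubramanya \cite{Bal}. We also fix a point $o\in Y$ and a loxodromic element $h\in G$. In case~(II) we put $Y:=X$ and let $h\in G$ be a contracting element. This means that $m\mapsto h^mo$ is a quasi-isometric embedding of $\ZZ$, and that balls disjoint from its image have uniformly bounded projection to that image. In both cases there is $\lambda>0$ with
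\[ d(o,go)\le\lambda|g|\qquad\text{for all } g\in G.\]
Every infinite normal subgroup contains such an element $h$, by \cite[Lemma~7.1]{Osin} in case~(I) and by \cite[Section~2]{Cou} in case~(II). \emph{Whenever an infinite normal subgroup $N$ is given, we choose $h\in N$.}

Let $E\ne G$ be the maximal virtually cyclic subgroup containing $h$, and put $A:=Eo$. The translates $gA$, $g\in G$, are called \emph{axes}. For an axis $B$ we write $\pi_B(x)$ for the non-empty set of points of $B$ nearest to $x\in Y$. We use the following two facts from the references above. There is $\theta>0$ such that:
\begin{enumerate}
\item[(A1)] Let $B$ be an axis, $p\in\pi_B(x)$, $q\in\pi_B(y)$ and $d(p,q)>\theta$. Then every geodesic from $x$ to $y$ has a subsegment $[x',y']$, with the same orientation, which lies within distance $\theta$ of $B$ and satisfies $d(x',p)\le\theta$ and $d(y',q)\le\theta$.
\item[(A2)] $\diam\pi_A(gA)\le\theta$ for all $g\in G\setminus E$.
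\end{enumerate}
By (A2) the stabilizer of $A$ is $E$. For points or non-empty subsets $U,V$ of $Y$ we set
\[ d_B(U,V):=\diam\bigl(\pi_B(U)\cup\pi_B(V)\bigr).\]
These quantities are $G$-invariant and satisfy the triangle inequality. Part~(c) of the next lemma is a form of Behrstock's inequality \cite{Beh}.

\begin{lemma}\label{proj}
Let $B\neq B'$ be axes and $x,y\in Y$.
\begin{enumerate}
\item[(a)] $d_B(x,y)\le d(x,y)+2\theta$. In particular $\diam\pi_B(x)\le2\theta$.
\item[(b)] If $p\in\pi_B(x)$, $q\in\pi_B(y)$ and $d(p,q)>\theta$, then
\[d(x,y)\ge d(x,B)+d(p,q)-3\theta.\]
\item[(c)] If $d_B(x,B')>6\theta$, then $d_{B'}(x,B)\le6\theta$ and
\[ d(x,B')\ge d(x,B)+d_B(x,B')-6\theta>d(x,B).\]
\item[(d)] Only finitely many axes $B$ satisfy $d_B(x,y)\ge21\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow directly from (A1).

For (c) let $z\in B'$, $p\in\pi_B(x)$ and $q\in\pi_B(z)$. By (a) and (A2) we have $d(p,q)\ge d_B(x,B')-3\theta$, so (b) gives the displayed estimate. If also $d_{B'}(x,B)>6\theta$, we would get $d(x,B)>d(x,B')$ as well, which is absurd.

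For (d) fix a geodesic from $x$ to $y$. By (A1), each axis in question yields a subsegment of length at least $15\theta$ within distance $\theta$ of that axis. If $z,z'$ are within distance $\theta$ of two distinct axes $B,B'$, then $d_B(z,z')\le3\theta+\theta+3\theta$ by (a) and (A2), and so $d(z,z')\le9\theta$. Hence two of the subsegments overlap in length at most $9\theta$, and their midpoints are at least $6\theta$ apart.
\end{proof}

In case~(I) we also use the bottleneck property of spaces quasi-isometric to trees (compare \cite{Man}). There is $\Delta>0$ such that every finite sequence from $x$ to $y$ with steps of length at most $\lambda$ passes within distance $\Delta$ of each point of each geodesic $[x,y]$.

\begin{lemma}\label{bottleneck}
In case {\rm (I)}, fix a geodesic word for $g\in G$. Let $z_1,\dots,z_k$ be points which lie in this order on a geodesic $[o,go]$, with $d(z_i,z_{i+1})>2\Delta$. Then the word has prefixes $g_1,\dots,g_k$ of increasing length with $d(g_io,z_i)\le\Delta$.
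\end{lemma}

\begin{proof}
Let $g_i$ be the shortest prefix with $d(g_io,z_i)\le\Delta$. Follow the orbit points of the prefixes up to $g_{i+1}o$, and continue to $z_{i+1}$ in small steps along a geodesic. Some point of this sequence is within distance $\Delta$ of $z_i$. That point is not within distance $\Delta$ of $z_{i+1}$, so it comes from a prefix shorter than $g_{i+1}$.
\end{proof}

\section{Facts about admissible products}\label{products}

We now study products in which long elements of $E$ serve as markers. The first two lemmas are versions of the extension lemma and of the admissible paths of \cite{Yang19}. We include the proofs because the action on $Y$ need not be proper.

\begin{definition}
An element $a\in G$ is \emph{$K$-reduced} if $a\notin E$, $d_A(o,ao)\le K$ and $d_A(o,a^{-1}o)\le K$.
\end{definition}

We fix an element $b\in G\setminus E$.

\begin{lemma}\label{reduce}
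There are $C>0$ and a map $g\mapsto\hat g\in\{g,\ b^{-1}g,\ gb,\ b^{-1}gb\}$ such that $\hat g$ is $C$-reduced for all but finitely many $g\in G$. This map is at most four-to-one.
\end{lemma}

\begin{proof}
Put $C_0:=6\theta+\max\{d_A(o,bA),d_A(o,b^{-1}A)\}$. By Lemma~\ref{proj}~(c) for the axes $A$ and $bA$, every $x\in Y$ satisfies $d_A(o,x)\le C_0$ or $d_A(o,b^{-1}x)\le C_0$. So we can choose $f\in\{1,b^{-1}\}$ with $d_A(o,fgo)\le C_0$, and then $f'\in\{1,b\}$ such that $\hat g:=fgf'$ satisfies $d_A(o,\hat g^{-1}o)\le C_0$. By Lemma~\ref{proj}~(a),
\[ d_A(o,\hat go)\le C:=C_0+d(o,bo)+2\theta .\]
If $\hat g\in E$, this says that $d(o,\hat go)\le C$, which leaves finitely many possibilities.
\end{proof}

For the rest of the article we put
\begin{gather*}
D:=2C+3\theta+1,\qquad L:=3D+26\theta+2,\\
M:=\#\{v\in E\colon d(o,vo)\le 2D+14\theta\}.
\end{gather*}

\begin{definition}
A product $g=a_0r_1a_1\cdots r_ka_k$ with $k\ge1$ is \emph{admissible} if all $a_i$ are $D$-reduced, and all $r_i$ belong to $E$ and satisfy $d(o,r_io)\ge L$. For $1\le i\le k$ we then write
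\[ g_i:=a_0r_1a_1\cdots r_{i-1}a_{i-1},\qquad B_i:=g_iA .\]
\end{definition}

\begin{lemma}\label{admissible}
An admissible product has the following properties.
\begin{enumerate}
\item[(a)] $d_{B_i}(o,g_io)\le D+7\theta$ and $d_{B_i}(o,go)\ge d(o,r_io)-2D-14\theta$ for $1\le i\le k$.
\item[(b)] $d(o,B_1)<d(o,B_2)<\dots<d(o,B_k)$.
\item[(c)] For every axis $B\notin\{B_1,\dots,B_k\}$ there are an index $0\le i\le k$ and an axis $B'$ with $d_B(o,go)\le d_{B'}(o,a_io)+12\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $B_0:=\{o\}$ and $B_{k+1}:=\{go\}$. Consecutive axes are distinct because $a_i\notin E$. For $1\le i\le k$ we have
\[ a_{i-1}^{-1}o\in g_i^{-1}B_{i-1}\subseteq a_{i-1}^{-1}A,\qquad a_io\in(g_ir_i)^{-1}B_{i+1}\subseteq a_iA .\]
Hence (A2) gives
\begin{equation}\label{neighbours}
d_{B_i}(g_io,B_{i-1})\le D+\theta,\qquad d_{B_i}(g_ir_io,B_{i+1})\le D+\theta,
\end{equation}
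and so $d_{B_i}(B_{i-1},B_{i+1})\ge L-2D-2\theta>12\theta$.

We claim that $d_{B_i}(o,B_{i-1})\le6\theta$. This is clear for $i=1$. If it holds for some $i<k$, then $d_{B_i}(o,B_{i+1})>6\theta$. Lemma~\ref{proj}~(c) now gives the claim for $i+1$, together with $d(o,B_i)<d(o,B_{i+1})$. This proves (b). The same induction from the other end gives $d_{B_i}(go,B_{i+1})\le6\theta$, and (a) follows from~\eqref{neighbours}.

Let $B$ be as in (c) and $1\le j\le k$. If both $d_B(o,B_j)$ and $d_B(go,B_j)$ exceeded $6\theta$, Lemma~\ref{proj}~(c) would give $d_{B_j}(o,go)\le12\theta$, contrary to (a). Therefore the largest $i\in\{0,\dots,k\}$ with $d_B(o,B_i)\le6\theta$ also satisfies $d_B(go,B_{i+1})\le6\theta$. Let $w:=g_ir_i$, or $w:=1$ if $i=0$. Then $wo\in B_i$ and $wa_io\in B_{i+1}$, so (c) holds with $B':=w^{-1}B$.
\end{proof}

The next two lemmas concern elements which move $o$ by almost the same distance.

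\begin{lemma}\label{decode}
Suppose that two admissible products have the same value $g$, and that their first factors $a,a'$ satisfy $|d(o,ao)-d(o,a'o)|\le1$. Then $aE=a'E$.
\end{lemma}

\begin{proof}
Assume that $B:=aA$ and $B':=a'A$ are distinct. By Lemma~\ref{proj}~(c) and symmetry we may suppose $d_B(go,B')\le6\theta$. Lemma~\ref{admissible}~(a) then gives
\[ d_B(o,B')\ge L-2D-20\theta=D+6\theta+2 .\]
Moreover $d(o,ao)\le d(o,B)+D$, since $a$ is $D$-reduced. By Lemma~\ref{proj}~(c) again,
\[ d(o,a'o)\ge d(o,B')\ge d(o,B)+D+2\ge d(o,ao)+2,\]
a contradiction.
\end{proof}

\begin{lemma}\label{middle}
Let $a,a'$ be $C$-reduced, with $Ea\ne Ea'$ and $|d(o,ao)-d(o,a'o)|\le1$. Then $aa'^{-1}$ is $D$-reduced.
\end{lemma}

\begin{proof}
By assumption $aa'^{-1}\notin E$. The points $x:=ao$ and $y:=aa'^{-1}o$ satisfy
\[ d(x,y)=d(o,a'o)\le d(o,x)+1\le d(x,A)+C+1 .\]
By Lemma~\ref{proj}~(b), every point of $\pi_A(y)$ is within distance $C+1+3\theta$ of every point of $\pi_A(x)$. Hence $d_A(o,y)\le D$. Exchanging $a$ and $a'$ gives the estimate for the inverse.
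\end{proof}

\section{Alphabets and collisions of cosets}\label{collisions}

In this section we turn an upper bound for the number of cosets of $H$ into a lower bound for $\omega_H$. We fix a power $r_0$ of $h$ with $d(o,r_0o)\ge L$ and put $c_0:=2|b|+|r_0|$.

\begin{definition}
An \emph{alphabet} is a set $\cA$ of $C$-reduced elements such that all distinct $a,a'\in\cA$ satisfy
\[ |d(o,ao)-d(o,a'o)|\le1,\qquad aE\ne a'E,\qquad Ea\ne Ea'.\]
\end{definition}

By Lemma~\ref{decode}, two admissible products which have the same value and begin with letters of the same alphabet begin with the same letter.

\begin{lemma}\label{alphabets}
{\rm (a)} For every integer $n\ge0$, the set of $C$-reduced elements $a$ with $n\le d(o,ao)<n+1$ is a union of at most $2M$ alphabets.

{\rm (b)} There is $c_1>0$ with the following property. If $R\ge1$ and $Z\subseteq\{g\in G\colon|g|\le R\}$ has at least $c_1$ elements, then $\{\hat g\colon g\in Z\}$ contains an alphabet with at least $\#Z/(c_1R)$ elements.
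\end{lemma}

\begin{proof}
Let $v\in E$. If $a$ and $va$ are both $C$-reduced, then
\[ d(o,vo)\le d_A(o,vao)+d_A(vao,vo)\le2C .\]
So every coset $Ea$ contains at most $M$ elements which are $C$-reduced. Taking inverses, the same holds for every coset $aE$. A greedy colouring proves (a). Part (b) follows from (a), Lemma~\ref{reduce} and the bound $d(o,\hat go)\le\lambda(R+2|b|)$.
\end{proof}

For a tuple $\mathbf a=(a_1,\dots,a_n)\in\cA^n$ we write $w(\mathbf a):=a_1r_0a_2r_0\cdots a_nr_0$.

\begin{proposition}\label{collision}
Let $H<G$ be a subgroup, $\cA$ a finite alphabet, and $\ell$ a number with $|ar_0|\le\ell$ for all $a\in\cA$. Suppose that
\[ \#\{Hw(\mathbf a)\colon\mathbf a\in\cA^n\}\le \e^{\kappa n+o(n)}\qquad(n\to\infty)\]
for some $\kappa<\log\#\cA$. Then
\[ \omega_H\ge\frac{\log\#\cA-\kappa/2}{\ell}.\]
\end{proposition}

\begin{proof}
Put $q:=\#\cA$. For $\mathbf a,\mathbf a'\in\cA^k$ with $a_k\ne a_k'$ we have
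\begin{equation}\label{twosided}
w(\mathbf a)w(\mathbf a')^{-1}=a_1r_0\cdots a_{k-1}r_0\,\bigl(a_ka_k'^{-1}\bigr)\,r_0^{-1}a_{k-1}'^{-1}\cdots r_0^{-1}a_1'^{-1}.
\end{equation}
For $k\ge2$ this product is admissible by Lemma~\ref{middle}, so its value determines $a_1$. Cancelling $a_1r_0$ and repeating, we see that for given $k$ the value determines $a_1,\dots,a_{k-1}$. Passing to the inverse, it also determines $a_1',\dots,a_{k-1}'$. Thus for each $k\ge1$ at most $q^2$ pairs give the same element~\eqref{twosided}. That element has length at most $2k\ell$.

Let $s>\omega_H$, and let $p_k$ be the number of pairs as above with $Hw(\mathbf a)=Hw(\mathbf a')$. For such a pair the element~\eqref{twosided} belongs to $H$. Hence $p_k\le K\e^{2sk\ell}$ with $K\ge1$ independent of $k$.

Now let $T_n$ be the number of all pairs $(\mathbf a,\mathbf a')\in\cA^n\times\cA^n$ with $Hw(\mathbf a)=Hw(\mathbf a')$. Sorting them by the last index at which the two tuples differ, we get
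\[ T_n=q^n+\sum_{k=1}^nq^{n-k}p_k\le K(n+1)\max\{q,\e^{2s\ell}\}^n .\]
On the other hand, the Cauchy--Schwarz inequality gives $T_n\ge q^{2n}\e^{-\kappa n-o(n)}$. Therefore
\[ 2\log q-\kappa\le\max\{\log q,\ 2s\ell\}.\]
The left hand side exceeds $\log q$, so it is at most $2s\ell$. We conclude by letting $s\searrow\omega_H$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Apply Lemma~\ref{alphabets}~(b) to balls. We obtain a sequence of radii $R\to\infty$ and alphabets $\cA_R$ with
\[ \log\#\cA_R\ge\omega_GR-o(R),\qquad \max\{|a|,|ar_0|\}\le R+c_0\quad\text{for } a\in\cA_R .\]
Suppose that $\omega_{G/H}<\omega_G$. For large $R$, Proposition~\ref{collision} applies with $\ell=R+c_0$ and $\kappa=\omega_{G/H}\,\ell$. In the limit it gives $\omega_H\ge\omega_G-\frac12\omega_{G/H}$.

It remains to treat an infinite normal subgroup $N$ with $\omega_{G/N}=\omega_G$, where the claim is $\omega_N\ge\frac12\omega_G$. As in \cite{Jae} we count conjugates. Since $h\in N$, the admissible products $ar_0a^{-1}$ with $a\in\cA_R$ belong to $N$. They are pairwise distinct and have length at most $2(R+c_0)$, which proves the claim.
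\end{proof}

\section{Elements without long projections}\label{runs}

For $Z\subseteq G$ we write $P_Z(s):=\sum_{g\in Z}\e^{-s|g|}$, and from now on $\omega:=\omega_G$. Our aim is a lower bound for the Poincar\'e series of the sets
\[ \Omega_\ell:=\{g\in G\colon d_B(o,go)<\ell\ \text{ for every axis } B\}.\]
The sequences $|h^m|$ and $d(o,h^mo)$ are subadditive and grow linearly, so
\[ \tau:=\lim_{m\to\infty}\frac{|h^m|}{d(o,h^mo)}\]
exists in $(0,\infty)$. In case~(II) we have $\tau=1$.

\begin{proposition}\label{manyelements}
If $G$ is divergent and $0<\rho<\omega\tau$, then $P_{\Omega_\ell}(\omega)\ge\e^{\rho\ell}$ for all sufficiently large $\ell$.
\end{proposition}

It matters for Theorem~B that $\rho$ can be taken arbitrarily close to $\omega\tau$. We need three lemmas. The first is an instance of the gap argument of \cite{DOP}, as used in \cite{ACT,Yang19}.

\begin{lemma}\label{bounded}
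For every $T>0$ the set $Z:=\{g\in G\colon d(o,go)\le T\}$ satisfies $P_Z(\omega)<\infty$.
\end{lemma}

\begin{proof}
Suppose not. By Lemmas~\ref{reduce} and~\ref{alphabets}~(a) there is an alphabet whose Poincar\'e series diverges at $\omega$. So there are a finite alphabet $\cA$ and $s>\omega$ with $\e^{-s|r_0|}P_\cA(s)>1$. Fix $a\in\cA$. For each $n\ge1$ the admissible products $w(\mathbf a)a$ with $\mathbf a\in\cA^n$ are pairwise distinct. Hence
\[ P_G(s)\ge\e^{-s|a|}\bigl(\e^{-s|r_0|}P_\cA(s)\bigr)^n\qquad\text{for all } n,\]
which contradicts $P_G(s)<\infty$.
\end{proof}

Next we consider elements which travel along a single axis. In case~(I) let $U$ be the set of all $u\in G$ for which some axis is within distance $\Delta+\theta$ of both $o$ and $uo$. In case~(II) let $U:=E$.

In case~(I), a geodesic word for $u\in U$ may stay far from the corresponding coset of $E$ in the Cayley graph. It is known that a word doing so advances only slowly along the axis, an idea used in \cite{Sis16,Choi}. Combined with Lemma~\ref{bounded}, it yields the following estimate.

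\begin{lemma}\label{moment}
Let $0<\rho<\omega\tau$ and $\varphi(g):=\e^{-\omega|g|+\rho\,d(o,go)}$. Then $\sum_{u\in U}\varphi(u)<\infty$.
\end{lemma}

\begin{proof}
For a finite set $F\subseteq G$, the set $FEF^{-1}$ is a finite union of sets $f\langle h\rangle f'$. Since $\rho<\omega\tau$, it follows that
\begin{equation}\label{cyclic}
\sum_{w\in FEF^{-1}}\varphi(w)<\infty .
\end{equation}
This settles case~(II).

In case~(I) put $T:=6\Delta+27\theta$. By Lemma~\ref{bounded}, the elements with $d(o,uo)<T$ contribute a finite amount. By the same lemma we can choose $K$ so large that
\[ V:=\{v\in G\colon d(o,vo)\le2T+2\Delta,\ |v|>K\}\quad\text{satisfies}\quad\sum_{v\in V}\varphi(v)\le\tfrac12 .\]
By Lemma~\ref{proj}~(d) there is a finite set $F\ni1$ with the following property: if $|v|\le K$ and $B$ is an axis with $d_B(o,vo)\ge21\theta$, then both $B$ and $v^{-1}B$ belong to $\{fA\colon f\in F\}$.

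Let $u\in U$ with $d(o,uo)\ge T$, and let $B$ be an axis as in the definition of $U$. By (A1), a geodesic $[o,uo]$ lies within distance $\Delta+3\theta$ of $B$. Divide it by points $o=z_0,z_1,\dots,z_n=uo$ into segments with lengths in $[T,2T]$. Lemma~\ref{bottleneck} provides successive prefixes $1=u_0,u_1,\dots,u_n=u$ of a geodesic word for $u$ with $d(u_io,z_i)\le\Delta$. The pieces $v_i:=u_{i-1}^{-1}u_i$ satisfy
\[ |u|=\sum_{i=1}^n|v_i|,\qquad T-2\Delta\le d(o,v_io)\le2T+2\Delta .\]
All points $u_io$ are within distance $2\Delta+3\theta$ of $B$, so
\[ d_{u_{i-1}^{-1}B}(o,v_io)\ge T-6\Delta-6\theta=21\theta .\]

Suppose that some piece is not in $V$, and let $v_i$ and $v_j$ be the first and the last such piece. Then $|v_i|,|v_j|\le K$. Hence $u_{i-1}^{-1}B=fA$ and $u_j^{-1}B=f'A$ with $f,f'\in F$. The element $w:=v_i\cdots v_j=u_{i-1}^{-1}u_j$ maps $f'A$ to $fA$, so $w\in FEF^{-1}$. If all pieces are in $V$, we put $w:=1$.

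In either case $u$ is a product of some elements of $V$, then $w$, then some elements of $V$, and the word lengths of these factors add up to $|u|$. Therefore $\varphi(u)$ is at most the product of the values of $\varphi$ on the factors. Summing over $u$ we obtain
\[ \sum_{u\in U,\ d(o,uo)\ge T}\varphi(u)\le\Bigl(\sum_{i\ge0}2^{-i}\Bigr)^2\sum_{w\in FEF^{-1}}\varphi(w),\]
which is finite by~\eqref{cyclic}.
\end{proof}

The third lemma cuts an element at its first long projection.

\begin{lemma}\label{factor}
There is $c_2>0$ such that, for all sufficiently large $\ell$, every $g\in G\setminus\Omega_\ell$ can be written as $g=g'ug''$ with
\[ g'\in\Omega_{\ell+c_2},\qquad u\in U,\qquad d(o,uo)\ge\ell-c_2,\qquad |g|\ge|g'|+|u|+|g''|-c_2 .\]
\end{lemma}

\begin{proof}
Let $\ell\ge21\theta$. Among the finitely many axes $B$ with $d_B(o,go)\ge\ell$ choose one nearest to $o$. Take $p\in\pi_B(o)$ and $q\in\pi_B(go)$, so that $d(p,q)\ge\ell-4\theta$. We claim that
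\begin{equation}\label{first}
d_{B'}(o,p)<\ell+6\theta\qquad\text{for every axis } B'.
\end{equation}
This is clear for $B'=B$. If it fails for some $B'\ne B$, then $d_{B'}(o,B)\ge\ell+6\theta$. By Lemma~\ref{proj}~(c) we get $d(o,B')<d(o,B)$ and $d_B(o,B')\le6\theta$. The latter implies $d_B(go,B')>6\theta$, and hence $d_{B'}(go,B)\le6\theta$. So $d_{B'}(o,go)\ge\ell$, contrary to the choice of $B$.

Let $[x',y']\subseteq[o,go]$ be the subsegment given by (A1). In case~(II) choose $g'$ with $g'A=B$ and $g'o=p$, and $u\in E$ with $g'uo=q$. Put $g'':=(g'u)^{-1}g$. Then $|g|\ge|g'|+|u|+|g''|-4\theta$, and $g'\in\Omega_{\ell+6\theta}$ by~\eqref{first}.

In case~(I) assume also $\ell>6\theta+2\Delta$, so that $d(x',y')>2\Delta$. By Lemma~\ref{bottleneck}, a geodesic word for $g$ splits as $g'ug''$ with $d(g'o,x')\le\Delta$ and $d(g'uo,y')\le\Delta$. The axis $g'^{-1}B$ shows that $u\in U$, and $d(o,uo)\ge\ell-6\theta-2\Delta$. Finally $g'\in\Omega_{\ell+9\theta+\Delta}$ by~\eqref{first} and Lemma~\ref{proj}~(a).
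\end{proof}

\begin{proof}[Proof of Proposition~\ref{manyelements}]
Choose $\rho'\in(\rho,\omega\tau)$. By Lemma~\ref{moment}, the sum of $\e^{-\omega|u|}$ over all $u\in U$ with $d(o,uo)\ge\ell-c_2$ is $O(\e^{-\rho'\ell})$. So Lemma~\ref{factor} gives a constant $K$ such that, for all large $\ell$ and all $s\in(\omega,\omega+1)$,
\[ P_G(s)\le P_{\Omega_{\ell+c_2}}(\omega)\,\bigl(1+K\e^{-\rho'\ell}P_G(s)\bigr).\]
The value $P_G(s)$ is finite, and by divergence it tends to infinity as $s\searrow\omega$. Hence $P_{\Omega_{\ell+c_2}}(\omega)\ge\e^{\rho'\ell}/K$, and the claim follows from $\rho'>\rho$.
\end{proof}

\section{Strictness in the case of divergent groups}\label{strict}

Throughout this section $G$ is divergent, $N$ is an infinite normal subgroup and $h\in N$. We put
\[ \|g\|:=\min\{|ng|\colon n\in N\}.\]
This function is subadditive because $N$ is normal. It vanishes on $N$ and satisfies $\|g\|\le|g|$. The next statement says that replacing any positive proportion of $|g|$ by $\|g\|$ strictly raises the critical exponent.

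\begin{proposition}\label{twisted}
For every $t\in(0,\omega)$ there exists $s>\omega$ with
\[ \sum_{g\in G}\e^{-(s-t)|g|-t\|g\|}=\infty .\]
\end{proposition}

\begin{proof}
Choose $\rho$ with $(\omega-t)\tau<\rho<\omega\tau$. For a large integer $m$ put
\[ r:=h^m\in N,\qquad \ell:=d(o,ro)-2D-26\theta,\]
and let $Z$ be the set of $C$-reduced elements of $\Omega_\ell$.

Put $c:=2d(o,bo)+4\theta$. By Lemma~\ref{proj}~(a), the map $g\mapsto\hat g$ sends $\Omega_{\ell-c}$ into $\Omega_\ell$. So Lemma~\ref{reduce} and Proposition~\ref{manyelements} give $P_Z(\omega)\ge c'\e^{\rho\ell}$ for large $m$, with $c'>0$ independent of $m$. On the other hand $|r|=(\tau+o(1))\ell$ as $m\to\infty$. We can therefore fix $m$ with $d(o,ro)\ge L$ and $P_Z(\omega)\e^{-(\omega-t)|r|}>M$. By monotone convergence there is $s>\omega$ with
\begin{equation}\label{supercritical}
P_Z(s)\,\e^{-(s-t)|r|}\ge M .
\end{equation}

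Consider the admissible products $g=a_0ra_1\cdots ra_k$ with $k\ge1$ and $a_0,\dots,a_k\in Z$. By Lemma~\ref{admissible}~(a) and (c), the axes $B_1,\dots,B_k$ are exactly the axes $B$ with $d_B(o,go)\ge\ell+12\theta$. Together with Lemma~\ref{admissible}~(b), this shows that $g$ determines $k$ and the sequence $B_1,\dots,B_k$. The element $g_i$ satisfies $g_iA=B_i$ and $d_{B_i}(o,g_io)\le D+7\theta$, which leaves at most $M$ possibilities for it. The elements $g_1,\dots,g_k,g$ determine $a_0,\dots,a_k$. So $g$ arises from at most $M^k$ tuples.

Since $r\in N$, we have
\[ |g|\le\sum_{i=0}^k|a_i|+k|r|,\qquad \|g\|\le\sum_{i=0}^k|a_i| .\]
It follows that
\[ \sum_{g\in G}\e^{-(s-t)|g|-t\|g\|}\ge\sum_{k\ge1}M^{-k}\,\e^{-(s-t)k|r|}\,P_Z(s)^{k+1},\]
and the right hand side is infinite by~\eqref{supercritical}.
\end{proof}

\begin{proof}[Proof of Theorem B]
If $\omega_{G/N}=0$, Theorem~A gives $\omega_N=\omega$, so equality holds in~\eqref{GC}. Assume now that
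\[ t:=\tfrac12\,\omega_{G/N}>0 .\]
Note that $2t\le\omega$. Take $s>\omega$ from Proposition~\ref{twisted} and fix $s'\in(\omega,s)$. For integers $0\le V\le R$ put
\[ Z(R,V):=\{g\in G\colon|g|\le R,\ \|g\|\le V\}.\]
Rounding up $|g|$ and $\|g\|$ in Proposition~\ref{twisted}, we find
\[ \sum_{R\ge0}\ \sum_{V=0}^R\#Z(R,V)\,\e^{-(s-t)R-tV}=\infty .\]
As $\sum_R(R+1)\e^{-(s-s')R}$ converges, there are pairs $(R,V)$ with $R$ arbitrarily large and $\#Z(R,V)\ge\e^{(s'-t)R+tV}$.

For such a pair, Lemma~\ref{alphabets}~(b) yields an alphabet $\cA$ with
\[ \log\#\cA\ge(s'-t)R+tV-\log(c_1R),\]
whose letters satisfy $|ar_0|\le R+c_0$ and $\|ar_0\|\le V+c_0$. Then $\|w(\mathbf a)\|\le n(V+c_0)$ for all $\mathbf a\in\cA^n$. So these words lie in at most $\e^{\kappa n+o(n)}$ cosets of $N$, where $\kappa:=2t(V+c_0)$. Using $V\le R$ and $s'>\omega\ge2t$, we get
\[ \log\#\cA-\kappa\ge(s'-2t)R-\log(c_1R)-2tc_0>0\]
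for large $R$. Hence Proposition~\ref{collision} applies and gives
\[ \omega_N\ge\frac{(s'-t)R-\log(c_1R)-tc_0}{R+c_0}.\]
Letting $R\to\infty$ we conclude that
\[ \omega_N\ge s'-t>\omega-\tfrac12\,\omega_{G/N}.\]
In both cases $\omega_N>\frac12\omega$, because $\omega_{G/N}\le\omega$ and $\omega>0$.
\end{proof}

\section{Conclusion and a construction of extremal examples}\label{conclusion}

Mapping class groups and outer automorphism groups of free groups are acylindrically hyperbolic (see \cite[Section~8]{Osin}). For them, Theorems~A and~B take the following form.

\begin{corollary}
Let $G$ be the mapping class group of a closed orientable surface of genus at least two, or $\mathrm{Out}(F_n)$ with $n\ge2$. Endow $G$ with any finite generating set.
\begin{enumerate}
\item[(a)] Every infinite normal subgroup $N$ satisfies $\omega_N>\frac12\omega_G$. If $G/N$ has exponential growth, then $\omega_N>\omega_G-\frac12\omega_{G/N}$.
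\item[(b)] Every subgroup $H$ satisfies $\omega_{G/H}\ge\min\{\omega_G,\ 2(\omega_G-\omega_H)\}$.
\end{enumerate}
\end{corollary}

It remains to construct the examples announced in the introduction. In the first one, all three growth rates are dictated by the long generators of a free group of infinite rank.

\begin{proof}[Proof of Theorem C~(a)]
Put
\[ t_k:=\lceil \e^{xk}/k^2\rceil,\qquad p_k:=2\lceil\e^{(1-x)k}\rceil\le4\e^{(1-x)k},\]
and choose $k_0\ge2$ with $\eta:=\sum_{k\ge k_0}t_k\e^{-xk}<1/200$. Take a ray and, for each $k\ge k_0$, attach $t_kp_k$ loops of length $k$ at distance $\log k$ from its origin. Let $G$ be the fundamental group of this graph, $X$ its universal cover, and $o$ a lift of the origin. Then $X$ is a proper tree, and we are in case~(II).

The group $G$ is free on the loops. We give weight $k$ to the generators coming from loops of length $k$. Let $Q$ be a free group with $t_k$ generators of weight $k$ for each $k\ge k_0$. Map $G$ onto $Q$ by a weight-preserving map of generators which is $p_k$-to-one in weight $k$. The kernel $N$ is infinite because $p_k\ge2$.

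A generator of weight $k$ has length $k+2\log k$. Counting generators gives $\omega_G\ge1$ and $\omega_{G/N}\ge x$. Conversely, $|g|$ is at least the total weight of the reduced word of $g$, which in turn is at least the weight of its image in $Q$. We have
\[ 2\sum_{k\ge k_0}t_kp_k\e^{-k}\le8\eta<1,\qquad 2\sum_{k\ge k_0}t_k\e^{-xk}=2\eta<1 .\]
Summing over all words, the first inequality gives $P_G(1)<\infty$ and the second gives $\omega_{G/N}\le x$. So $G$ is convergent with $\omega_G=1$, and $\omega_{G/N}=x$.

Let $\sigma:=1-\frac x2$. Let $\psi$ be the function on $Q$ which equals $p_k\e^{-\sigma k}$ on the generators of weight $k$ and their inverses, and vanishes elsewhere. Summing over all words which become trivial in $Q$, we get $P_N(\sigma)\le\sum_{j\ge0}\psi^{*j}(1)$. Moreover
\[ \|\psi\|_2^2=2\sum_{k\ge k_0}t_kp_k^2\e^{-2\sigma k}\le32\eta<\tfrac14 .\]
By Haagerup's inequality \cite{Haa}, convolution with a function $\psi$ supported on words of length one has norm at most $2\|\psi\|_2$ on $\ell^2(Q)$. This is less than $1$, so $P_N(\sigma)<\infty$ and $\omega_N\le\sigma$. Theorem~A gives the reverse inequality.
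\end{proof}

\begin{proof}[Proof of Theorem C~(b)]
By Theorem~A all pairs lie in the triangle. For the converse let $m,p,k\ge2$ be integers, $n:=mpk$ and $G:=F_n$. Let $x_1,\dots,x_m$ be a basis of $F_m$. For $j\in\ZZ/p\ZZ$ let $y_j\in(\ZZ/p\ZZ)\wr\ZZ$ be the element which adds $j$ to the current lamp and then moves one step to the right. The $y_j$ generate a free semigroup.

Map the basis of $G$ in a $k$-to-one manner onto the set of pairs $(x_i,y_j)$. Let $Q$ be the image and $N\ne\{1\}$ the kernel of the resulting homomorphism. The ball of integer radius $R$ in $Q$ has between $(mp)^R$ and $(2mp+1)^R$ elements. Hence
\[ \omega_G=\log n+O(1),\qquad\omega_{G/N}=\log(mp)+O(1),\]
where all implied constants are absolute.

The projection $Q\to F_m$ has amenable kernel. By Kesten's theorems \cite{Kes}, the image in $Q$ of the simple random walk on $G$ therefore has the same spectral radius as the simple random walk on $F_m$, namely $\sqrt{2m-1}/m$. Grigorchuk's cogrowth formula \cite{Gri} now reads
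\[ 2n\,\frac{\sqrt{2m-1}}{m}=\e^{\omega_N}+(2n-1)\e^{-\omega_N}.\]
Since $\omega_N\ge\frac12\log(2n-1)$, the right hand side lies between $\e^{\omega_N}$ and $2\e^{\omega_N}$. Thus
\[ \omega_N=\log n-\tfrac12\log m+O(1).\]

Given $\alpha,\beta\ge0$ with $\alpha+\beta\le1$, let $n\to\infty$ in such a way that $\log m/\log n\to\alpha$ and $\log p/\log n\to\beta$. The corresponding pairs converge to $(\alpha+\beta,\,1-\frac\alpha2)$, and every point of the triangle is of this form.
\end{proof}

\end{document}
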